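\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{}
\newcommand{\proof}[1][]{\noindent{\it Proof#1: }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\vspace{3mm}}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\del}{\partial}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title{Fundamental Groups of Spaces of\\ Smooth Hypersurface Sections}
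\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every smooth projective variety and every $d\geq2$ we present the fundamental group
of the space of smooth hypersurface sections of degree $d$. The presentation is given by
a recursion on the dimension. Its only input is the set of matching paths of a flag of
Lefschetz pencils, which does not depend on $d$. This extends L\"onne's theorem from
projective space to all varieties, and a variant covers complete intersections.
For $d=1$ the same input does not determine the group.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^N$ be a smooth connected complex projective variety of dimension
$n\geq1$. Let $V\subset H^0(X,\cO(d))$ be a subspace containing the restrictions of all
forms of degree $d$, for instance the whole space. We call a section \emph{smooth} on a
submanifold if it vanishes transversally there. The sections which are not smooth on $X$
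form the discriminant cone $\cD\subset V$, and
$$
\cU_{X,d}\quad=\quad(V-\cD)/\CC^*
$$
is the space of smooth hypersurface sections. Dolgachev and Libgober \cite{dl} asked for
its fundamental group. For projective space the answer is due to Zariski \cite{z} if
$n=1$, and to L\"onne in general.

\begin{thm}[L\"onne \cite{lo}]
The group $\pi_1(\cU_{\PP^n,d})$ has $(d-1)^n$ generators, indexed by the vertices of a
Dynkin diagram of $x_1^d+\cdots+x_n^d$. It is presented by the commutation, braid and
triangle relations of this diagram, one asymptotic relation for each generator, and one
projective relation.
\end{thm}

We give a presentation for every $X$. The variety enters only through the following
\emph{matching data}, which do not involve $d$.

Choose general linear forms $w,x_0,\dots,x_n$. Put $M_n=X-\{w=0\}$ and set $w=1$ there.
For $k=n,\dots,0$ in turn, the function $x_k$ has $m_k$ non-degenerate critical points
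on $M_k$, with distinct values. (All points of the finite set $M_0$ count as critical.)
Choose a large disc $\DD_k$, a general point $\xi_k$ on its boundary, and a
distinguished system of general paths $\gamma_{k,p}$ in $\DD_k$ from $\xi_k$ to the
critical values. They define a geometric basis
$$
S_k=(\tau_{k,1},\dots,\tau_{k,m_k})
$$
of a free group. For $k\geq1$ let $M_{k-1}$ be the fibre over $\xi_k$. The next disc
$\DD_{k-1}$ is to contain the critical values of $x_{k-1}$ on all fibres over the paths.
When the fibre moves along $\gamma_{k,p}$, exactly two of these values collide, along an
arc called the \emph{matching path}. We record it by a geometric basis $S_{k,p}$ of the
free group on $S_{k-1}$ whose first two members are joined by this arc.

Now fix $d\geq2$. Define ordered sets of generators by
$$
T_0=S_0,\qquad T_k=\big(S_k,\,T_{k-1}^{(1)},\dots,T_{k-1}^{(d-1)}\big),
$$
where $T^{(i)}$ is a copy of $T$ with elements $t^{(i)}$. Let $T_{k,p}$ be $T_{k-1}$ with
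its initial segment $S_{k-1}$ replaced by $S_{k,p}$. On level $k$ we write
$\tau_p=\tau_{k,p}$ and $\tau=\tau_1\cdots\tau_{m_k}$, we let $\s_i$ be the ordered
product of $T_{k-1}^{(i)}$, and we put $\bar t^{(i)}=(t^{(i+1)})^{-1}t^{(i)}t^{(i+1)}$.
We say that $a$ and $b$ \emph{braid} if $aba=bab$.

The relations $R_0$ say that the elements of $T_0$ commute. For $k\geq1$ the relations
$R_k$ are the following, with $s,t\in T_{k-1}$:
\begin{enumerate}
\item the relations $R_{k-1}$ in each copy, and $[s^{(i)},t^{(j)}]=1$ for $|i-j|\geq2$;
\item $t^{(i)}$ and $t^{(i+1)}$ braid, and if $s$ precedes $t$ then
$$[s^{(i+1)},t^{(i)}]=[\bar s^{(i)},t^{(i+1)}]=[s^{(i)},\bar t^{(i)}]=1;$$
\item $[\tau_p,t^{(i)}]=1$ for $i\geq2$, and $[\tau_p,\s_1^{-1}\tau_q\s_1]=1$ for $p<q$;
\item if $T_{k,p}^{(1)}=(a,b,e_3,e_4,\dots)$, then $\tau_p$ braids with $a$, $b$ and
$b^{-1}ab$, and both $\tau_p$ and $(ab)^{-1}\tau_p\,ab$ commute with every $e_j$.
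\end{enumerate}
Finally let $\zeta_0$ be the product of $T_0$, and put
$$
\theta_k=\s_{d-1}\cdots\s_1\tau,\qquad \zeta_k=\iota(\zeta_{k-1})\,\theta_k,
$$
where $\iota$ replaces each letter $t$ by $t^{(1)}t^{(2)}\cdots t^{(d-1)}$.

\begin{main}
For every $X$ and every $d\geq2$ the group $\pi_1(\cU_{X,d})$ is presented by the
$\sum_k m_k(d-1)^{n-k}$ generators $T_n$, the relations $R_n$, and the following
relations on level $n$:
\begin{enumerate}
\setcounter{enumi}{4}
\item for $d\geq3$, the element $\theta_n\s_1\cdots\s_{d-1}$ commutes with $\s_{d-1}$;\\
for $d=2$, the element $\theta_n$ commutes with every $t^{(1)}$;
\item $\zeta_n=1$.
\end{enumerate}
If vi) is omitted, the group presented is $\pi_1(V-\cD)$.
\end{main}

For $X=\PP^n$ we have $m_0=1$ and all other $m_k$ vanish. There are $(d-1)^n$ generators,
as in L\"onne's theorem, but for $d\geq3$ the single relation v) takes the place of his
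family of asymptotic relations. The proof does not use his theorem.

\paragraph{1.)}
Beyond projective space the group has been determined for special classes of varieties.
These include curves with a linear system of large degree \cite{dl,sh}, systems of
Weierstrass fibrations \cite{lo3}, and trigonal and hyperelliptic systems on Hirzebruch
surfaces \cite{bl,sa}. See \cite{sa} for a recent account of the problem. The Main
Theorem covers all proper multiples of all very ample bundles, in all dimensions.
Theorem \ref{ci} extends it to spaces of smooth complete intersections.

\paragraph{2.)}
The proof studies hypersurfaces close to a union of $d$ members of a pencil. Their
discriminant arises from that of $d$ points on a punctured line by replacing one
component with a cluster of parallel sheets. This is a regeneration in the sense of
Moishezon and Teicher \cite{mt}, where the three cusps of our lemma \ref{tangency}
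already occur. The hierarchy of scales is that of Hefez and Lazzeri \cite{hl} and
L\"onne \cite{lo,lo2}. The use of polar curves goes back to Gabrielov \cite{ga}.
Matching paths are due to Donaldson, see \cite{amp}, and the description of a manifold by
iterated braid data is due to Auroux \cite{au}.

\paragraph{3.)}
Matching data persist under small deformations of $X$. So for $d\geq2$ the group
$\pi_1(\cU_{X,d})$ is a deformation invariant of $X\subset\PP^N$, and it does not depend
on $V$. One would like the same theorem for every very ample bundle, that is for $d=1$.
We give no presentation in that case, and none in terms of these data can exist:

\begin{prop}\label{sharp}
The Fermat quartic $X\subset\PP^2$ and a general quartic $X'$ admit the same matching
data, but $\pi_1(\cU_{X,1})$ and $\pi_1(\cU_{X',1})$ are not isomorphic.
\end{prop}

\section{critical values}

From now on $d\geq2$. Paths are composed from left to right. The complement of a finite
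set in $\CC$ is based at $\ii\infty$, and a geometric basis is ordered so that its
product is the counterclockwise loop around all points. If the points have distinct real
parts, vertical rays give the \emph{vertical basis}, ordered from left to right. Any two
geometric bases are related by Hurwitz moves $(s,t)\mapsto(t,t^{-1}st)$ and their
inverses. Whenever the linear forms, the $\xi_k$ or the paths have to be general, we
perturb them slightly. This does not change the matching data.

Let $Y$ be a transversal linear section of $X$ of dimension $k$ which is transversal to
$w=0$. Write $Y^\infty=Y\cap\{w=0\}$ and $M=Y-Y^\infty$, and let $\cD_Y$ be the set of
sections which are not smooth on $Y$. We regard $g\in V$ as the function $g/w^d$ on $M$.
Let $\Omega$ be the irreducible variety of pairs $(Y,g)$ with $g$ smooth on $Y^\infty$.
For such a pair, $g-z\in\cD_Y$ if and only if $z$ is a critical value of $g$ on $M$.

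\begin{lemma}\label{finite}
The critical points of $g$ stay away from $Y^\infty$, uniformly on compact subsets of
$\Omega$. Their number $\mu_k$, counted with multiplicity, is finite and constant. For
every $g$ and a general linear function $\ell$, the function $g+\ell$ has $\mu_k$
distinct critical values.
\end{lemma}

\proof
In local coordinates $(w,y)$ at a point of $Y^\infty$, the critical points of $g/w^d$
satisfy $\del_yg=0$ and $w\del_wg=d\cdot g$. At $w=0$ these equations say that $g$ is not
smooth on $Y^\infty$. So the critical locus is compact in the affine variety $M$, hence
finite, and its length is conserved. By Sard's theorem $g+\ell$ is a Morse function for
general $\ell$. The difference of the critical values at $p\neq q$ has the non-zero
differential $\ell\mapsto\ell(p)-\ell(q)$.
\qed

\begin{lemma}\label{codim}
For fixed $Y$ and for $g$ outside a set of codimension two, each singular level of $g$
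has one node, two nodes, or one point of type $A_2$.
\end{lemma}

\proof
Polynomials of degree two realise all $2$-jets at a point. So for $k\geq1$ the pairs
$(g,p)$ with $p$ a degenerate critical point form an irreducible variety of dimension
$\dim V-1$. At its general point the Hessian has a one-dimensional kernel $\CC v$. We
claim that the cubic term along $v$ is in general non-zero. This is clear for $d\geq3$.
If $d=2$ and $M$ is linear, there are no degenerate critical points in $\Omega$. If $M$
is not linear, then for general $(p,v)$ there is an affine linear $\ell$ which vanishes
at $p$ to second order on $M$ and has non-zero Hessian on $v$. Adding $\ell\ell'$ to $g$,
where $\ell'(p)=0\neq d\ell'(v)$, changes the cubic term.

The condition that an $A_2$ point $p$ stays degenerate has differential
$h\mapsto dh_p(v)$. The condition that two critical values agree has differential
$h\mapsto h(p)-h(q)$. Subschemes of length three impose independent conditions on
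quadrics. Hence neither three nodes, nor an $A_2$ point and a second singular point,
can share a level along a hypersurface.
\qed

Now let $k\geq1$ and let $x$ be a general linear function. The pencil spanned by $x$ and
$w$ has members $Y_c$, $c\in\PP^1$, and a smooth base locus $A$. The nodal members lie
over a finite set $C=\{c_p\}\subset\CC$. Put $\mu=\mu_{k-1}$. On $Y_c-A$ a section $g$
takes values in the fibre of $\cO_{\PP^1}(d)$ over $c$. The critical points on all
members, together with the nodes, form the \emph{polar curve} $\Lambda$. Their values
form a curve $\Delta$ with fibres $\Delta_c$.

\begin{lemma}\label{polar}
For general $g$ the following hold.
\begin{enumerate}
\item $\Lambda$ is compact and disjoint from $A$.
\item There is a finite set $Z\subset\CC-C$ such that $\Delta_c$ has $\mu$ points for
$c\notin C\cup Z$. Over $Z$ the curve $\Delta$ has only nodes and cusps, at which the
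family of levels $\{x=c,\ g=z\}$ is versal.
\item At the node of $Y_{c_p}$ there are coordinates with $x=c_p+v^2+\sum y_i^2$ and
$g=\phi(v)$, where $\phi'(0)\neq0$. The other $\mu-2$ critical values on $Y_{c_p}$ are
distinct and different from $\phi(0)$.
\end{enumerate}
\end{lemma}

\proof
The proof of lemma \ref{finite} is local along $A$, where all members are smooth, and
gives i). For ii) use lemma \ref{codim}, and apply Sard's theorem to the projections to
$V$ from the loci of $A_2$ points and of binodal levels. For iii) note that $x$ has a
non-degenerate critical point on the level of a general $g$ through the node. Take $g$
as a coordinate and apply the Morse lemma with a parameter. The last assertion follows as
in lemma \ref{finite}.
\qed

So a path $\gamma$ to $c_p$ which avoids $Z$ contracts an arc between two points of
$\Delta$. A geometric basis is \emph{adapted} to $\gamma$ if this arc joins its first two
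members. We write $\cP\subset V$ for the space of binary forms of degree $d$ in $x,w$.

\begin{lemma}\label{multiple}
Let $P\in\cP$ have no root in $C$ and a single multiple root $c$. Let $h$ range over a
compact set of sections which are smooth on $Y_c$, and also on $A$ unless $P$ is a $d$-th
power. Then $P+\e h$ is smooth on $Y$ for all small $\e\neq0$.
\end{lemma}

\proof
Otherwise singular points accumulate at a point of $Y_c$. Suppose that there $P=v^r$ for
a local equation $v$ of $Y_c$. In coordinates $(v,y)$ the singular points satisfy
$\del_yh=0$ and $rh=v\del_vh$, so in the limit $h$ is not smooth on $Y_c$. In the
remaining case the point lies on $A$. In coordinates $(x,w,y)$ Euler's formula gives
$\del_yh=0$ and $d\cdot h=x\del_xh+w\del_wh$, so in the limit $h$ is not smooth on $A$.
\qed

\begin{lemma}\label{cylinder}
The sections $g$ with $g+\CC w^d\subset\cD_Y$ form a set of codimension at least two.
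The same holds for the sections with $g+\CC x^d\subset\cD_{Y^\infty}$.
\end{lemma}

\proof
By Bertini's theorem the hypersurface $g=0$ in $Y$ is then singular at a point of
$Y^\infty$. These are $k+1$ linear conditions at a point which varies in dimension $k-1$.
The second case is the same.
\qed

\section{Zariski arguments}

We use the following form of the theorem of Zariski and van Kampen.

\begin{thm}[Nori {\cite[Lemma 1.5]{no}}, Shimada {\cite[Cor.~1.1]{sh}}]\label{zvk}
Let $q:U\to B$ be a submersion of smooth irreducible varieties whose fibres are non-empty
and irreducible outside a subset of codimension two. Let $U^\circ$ be the preimage of a
dense Zariski open set over which $q$ is locally trivial, and let $U_b\subset U^\circ$ be
a fibre.
\begin{enumerate}
\item The sequence $\pi_1U_b\to\pi_1U\to\pi_1B\to1$ is exact.
\item If $B$ is an affine space, then $\pi_1U$ is the largest quotient of $\pi_1U_b$ on
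which the kernel of $\pi_1U^\circ\to\pi_1U$ acts trivially. The action is by transport of
pointed fibres.
\end{enumerate}
\end{thm}

Let $\Omega^\circ\subset\Omega$ be the open set where the $\mu_k$ critical values are
distinct. The fundamental groups $\Phi$ of their complements in $\CC$ form a local system
of free groups on $\Omega^\circ$.

\paragraph{Definition}
$K_k$ is the largest quotient of $\Phi$ on which the kernel of
$\pi_1\Omega^\circ\to\pi_1\Omega$ acts trivially.

\medskip
Thus $K_k$ extends to a local system on $\Omega$. In particular the van Kampen relations
at the nodes and cusps of $\Delta$ hold in $K_{k-1}$.

\begin{lemma}\label{plane}
Let $Y$, $x$ and $F\in V$ be general. Let $\cE\subset V$ be an affine subspace which
contains the plane $\{F-ux-z\mid u,z\in\CC\}$ and whose members agree on $Y^\infty$. Then
$\pi_1(\cE-\cD_Y)=K_k$.
\end{lemma}

\proof
The discriminant is finite over $\cE/\CC w^d$. By van Kampen's theorem
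$\pi_1(\cE-\cD_Y)$ is the quotient of $\Phi$ by the action of
$\pi_1(\cE\cap\Omega^\circ)$. Since $\cE$ is contractible, this group maps into the
kernel of $\pi_1\Omega^\circ\to\pi_1\Omega$. We show that the line $F+\CC x$ already
generates this kernel.

The linear functions $\ell$ such that a given component of the hypersurface
$\Omega-\Omega^\circ$ is invariant under $\CC\ell$ form a subspace, which is proper by
lemma \ref{finite}. So no component is invariant under $\CC x$, and theorem \ref{zvk}\,i)
applies to $\Omega^\circ\to\Omega/\CC x$. The base is homotopy equivalent to $\Omega$.
\qed

For $k=0$ the plane meets the discriminant in $m_0$ lines in general position. Hence
$K_0=\langle T_0\mid R_0\rangle$.

\begin{lemma}\label{binary}
Let $Y=X$ and let $F$ be general. Then $\Phi\to\pi_1(V-\cD)$ is onto, and
$\pi_1\big((F+\cP)-\cD\big)\to\pi_1(V-\cD)$ is an isomorphism.
\end{lemma}

\proof
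Here $\Omega=V-\cD_{X^\infty}$. By lemma \ref{cylinder} and theorem \ref{zvk}\,i) the
line $F+\CC x^d$ generates $\pi_1\Omega$. We have seen that the line $F+\CC x$ generates
the kernel of $\pi_1\Omega^\circ\to\pi_1\Omega$. So $(F+\cP)\cap\Omega^\circ$ generates
$\pi_1\Omega^\circ$. Linking numbers show that $F+\cP$ meets every component of
$V-\Omega^\circ$. As $F$ is general, it meets it transversally at general points.

By lemma \ref{cylinder}, theorem \ref{zvk}\,ii) applies to the projections along $w^d$ of
both $U=V-\cD$ and $U'=(F+\cP)-\cD$, with open parts given by $\Omega^\circ$. They have
the same fibre, and $\pi_1U'^\circ\to\pi_1U^\circ$ is onto. So the kernel for $U'$ maps
onto a normal subgroup of $\pi_1U^\circ$ which contains a meridian of every removed
divisor. This is the kernel for $U$. Hence both groups are the same quotient of $\Phi$.
\qed

\section{local models}

We keep $Y$, $x$ and a general $g$. Let $\cS$ be either the space of monic polynomials of
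degree $d$ in $x$, or $\cP-\{0\}$. For $\e\neq0$ put
$$
\cD_\e=\{P\in\cS\mid P+\e g\in\cD_Y\},\qquad \cD_0=\Sigma\cup\bigcup_pH_p .
$$
Here $\Sigma$ consists of the $P$ with a multiple root, and $H_p=\{P(c_p)=0\}$. Let
$\Sigma^\circ$ be the set of $P$ with one double root, all other roots simple, and no
root in $C$.

\begin{lemma}\label{cluster}
On compact sets $\cD_\e$ tends to $\cD_0$ as $\e\to0$. Near $P$ it has one part for each
root of $P$ which is multiple or lies in $C$. A simple root $c_p$ gives a smooth
hypersurface close to $H_p$. A double root $c\notin C$ gives a part which meets a normal
line to $\Sigma$ in the \emph{cluster} $\e(\Delta_c+o(1))$. On a surface whose
coordinates are the position of this root and the normal coordinate, the part is locally
isotopic to $\Delta$.
\end{lemma}

\proof
A singular point of $P+\e g=0$ does not lie on $A$, since $g$ is smooth on $A$. So it
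lies on the compact curve $\Lambda$, and it tends to a singular point of $P=0$. At a
simple root $c_p$ this is a node, which is versally unfolded by $P(c_p)$.

At a double root write $P=U\cdot((x-u)^2-z)$ with a unit $U$. Divide the equation by $U$,
eliminate $x$ by the condition that its $x$-derivative vanishes, and put $z=\e z'$. The
equation becomes $z'=(g/U)|_{x=u}+O(\e)$. By lemma \ref{polar} this is a small
deformation of a family which is versal at each of its singular members.
\qed

Let $\Pi$ be a general affine plane in $\cP$, or a plane $\{P-ux-z\}$ with $P$ general
and monic. The singular points of $\Pi\cap\cD_0$ are of three kinds:
\begin{itemize}
\item \emph{nodes}, where $P$ has two double roots, a double root and a simple root in
$C$, or two simple roots in $C$;
\item \emph{cusps}, where $P$ has a triple root;
\item \emph{tangencies}, where $P$ has a double root in $C$.
\end{itemize}
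None of these multiple roots lies in $Z$. Take a small bidisc around such a point, and
then $\e>0$ much smaller. The fundamental group of the complement of $\cD_\e$ in the
bidisc is a quotient of the free group of a fibre. We call its relations the \emph{local
relations}.

\subsection{nodes and cusps}

\begin{lemma}\label{node}
At a node the local relations say that each generator of one branch commutes with each
generator of the other.
\end{lemma}

\proof
By lemma \ref{cluster} the complement is a product of two punctured discs.
\qed

\begin{lemma}\label{cusp}
At a cusp take a fibre in which the two clusters are horizontal translates of each other,
up to the error in lemma \ref{cluster}. Let $(t_j)$ on the left and $(t_j')$ on the right
be the translates of any geometric basis of $\Delta_c$. Put
$\bar t_j=t_j'^{-1}t_jt_j'$. The local relations say that $t_j$ and $t_j'$ braid and that
$$
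[t_i',t_j]=[\bar t_i,t_j']=[t_i,\bar t_j]=1\qquad\text{for }i<j.
$$
\end{lemma}

\proof
Near the triple root $c$ the curve $\Lambda$ has $\mu$ sheets, on which $g=g_j(x)$. Apply
Weierstrass preparation to $P+\e g_j$. In suitable coordinates $\cD_\e$ is the union of
the curves
$$
(z-\e\beta_j)^2=(u-\e\alpha_j)^3,
$$
where $\alpha_j,\beta_j$ are holomorphic in $(u,z,\e)$ and the $\beta_j(0)=g_j(c)$ are
distinct. For $|u|\geq R\e^{2/3}$, with $R$ large, the branches are
$z=\pm u^{3/2}+\e(\beta_j(0)+o(1))$, and they are disjoint. For $|u|\leq R\e^{2/3}$
rescale $(u,z)$ by $(\e^{2/3},\e)$. The curve then tends to the model
$$
z=\beta_j(0)\pm u^{3/2}.
$$
Its $\mu$ cuspidal components meet each other transversally at smooth points, and there
are no triple points. So the curve is isotopic to the model, and the models for all
configurations $(\beta_j(0))$ are isotopic to each other. Since the braid group is
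transitive on geometric bases, we may assume that $\beta_1(0)<\dots<\beta_\mu(0)$ are
real and that the basis is vertical.

All singular fibres now lie on the three rays $u^3\geq0$. Let $u$ decrease along the
positive axis. The point of $t_i'$ crosses that of $t_j$ exactly for $i<j$, which gives
$[t_i',t_j]=1$. Near $u=0$ the basis is therefore $(t_1,t_1',t_2,t_2',\dots)$, and the
cusps give the braid relations. Turning a small $u$ by $\pm2\pi/3$ preserves the model
and performs a half twist on every pair. By the braid relation this replaces
$(t_j,t_j')$ with $(t_j',\bar t_j)$ or $(\bar t_j,t_j)$. So the other two rays give the
other two sets of commutators.
\qed

\subsection{tangencies}

At a tangency write $P=U\cdot((x-c_p-u)^2-z)$. Then $\Sigma=\{z=0\}$ and
$H_p=\{z=u^2\}$. Two points of the cluster are much closer to each other than to the
rest.

\begin{lemma}\label{tangency}
In a fibre with $u^2<0$ let $\tau_p$ be the vertical generator of $H_p$. Let
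$(a,b,e_3,\dots,e_\mu)$ be any geometric basis of the cluster in which $a$ and $b$ are
joined by the short arc between the close pair. Then the local relations are those of
iv).
\end{lemma}

\proof
There are $\mu-2$ unramified sheets of $\Lambda$, which give smooth branches
$z=\e\beta_j$, $j\geq3$. On the sheet through the node we have $x=c_p+v^2$ and
$g=\phi(v)$. Weierstrass preparation and a translation of $v$ turn $P+\e g$ into
$$
(v^2-u-\e\alpha)^2+\e\kappa v+\e\beta_0-z ,
$$
where $\alpha,\kappa,\beta_j$ are holomorphic in $(u,z,\e)$ and $\kappa(0)\neq0$. We
absorb $\alpha$ and $\beta_0$ into the coordinates. Then the $\beta_j(0)$, $j\geq3$, are
distinct and non-zero.

For $|u|\leq R\e^{2/3}$ rescale $(u,z)$ by $(\e^{2/3},\e^{4/3})$. The limit is the curve
of critical values of $(v^2-u)^2+\kappa(0)v$. For $\kappa(0)=8$ it is
$$
u=v^2+2v^{-1},\qquad z=4(v^{-2}+2v).
$$
It has three cusps, at $u^3=27$, and no other singular point. For $|u|\geq R\e^{2/3}$ the
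three critical values are $u^2$ and $\pm\e\kappa\sqrt u$, up to factors close to $1$. The
only collisions there are two transversal intersections of the first value with each
branch $z=\e\beta_j$. This description holds for all admissible $\kappa(0)$ and
$\beta_j(0)$. So we may deform them until $0<\beta_3<\dots<\beta_\mu$ are real constants
and the given basis is vertical.

Turn $u$ through a right angle in either direction. In one case $u^2$ reaches
$\e\beta_j$ from above, which gives $[\tau_p,e_j]=1$. In the other case it first passes
below $a,b,e_3,\dots,e_{j-1}$. By induction on $j$ this gives
$[(ab)^{-1}\tau_p\,ab,e_j]=1$.

It remains to treat the cusps. Let $\kappa(0)=8$. For real $u>3$ the three values are
real, and the largest meets its neighbour as $u$ decreases to $3$. The curve is invariant
under turning $u$ by $2\pi/3$ and $z$ by $4\pi/3$. Along a large circle the close pair
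turns by only $\pi/3$ during this motion. So the vanishing arcs of successive cusps
differ by a half twist of the pair. Hence $\tau_p$ braids with three consecutive members
of the Hurwitz sequence $\dots,a,b,b^{-1}ab,\dots$. Any three consecutive members give a
complete set of relations, since they come from a generating system of loops around the
three cusps.
\qed

\section{unions of fibres}

We now prove the following statement by induction on $k$. Here $Y$ is the closure of
$M_k$.

\begin{prop}\label{affine}
There is a section $F_k$ with $(Y,F_k)\in\Omega^\circ$, and a geometric basis of $\Phi$
labelled by $T_k$, such that $K_k=\langle T_k\mid R_k\rangle$. If $k<n$, then for general
sections close to $F_k$ the basis $T_{k+1,p}$ is adapted to $\gamma_{k+1,p}$.
\end{prop}

For $k=0$ take $F_0=x_0$. For $k\geq1$ put $x=x_k$ and $\gamma_p=\gamma_{k,p}$. Let $g$
be a general section close to $F_{k-1}$, and move the paths slightly off $Z$.

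\subsection{a path system}

Extend the $\gamma_p$ by a common segment from $\xi_k$ to a distant general point, and
transport $T_{k-1}$ and the $T_{k,p}$ along it. After an affine change of $x$ this point
is $0$, and $\DD_k$ lies in the sector $\pi/2d<\arg x<\pi/d$.

By Riemann's existence theorem there is a monic polynomial $P_1$ with real critical
values $\lambda_1<\dots<\lambda_{d-1}$ and the following property. The preimage of the
upper half plane has components $U_1,\dots,U_d$, and $U_i$ touches $U_{i+1}$ at the
critical point over $\lambda_i$. After multiplying $x$ by a $d$-th root of unity in
$P_1$, we may assume that $U_1$ is asymptotic to the sector $0<\arg x<\pi/d$. Put
$$
P_\rho(x)=\rho^dP_1(x/\rho),\qquad F_k=P_\rho+\e g,\qquad 0<\e\ll\rho^d\ll1 .
$$
The critical points of $P_\rho$ lie in a small disc around $0$ which misses $Z$. Moreover
$P_\rho$ maps $\DD_k$ injectively into the upper left quadrant, far from its critical
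values.

The section $F_k$ is smooth on $Y^\infty$ by lemma \ref{multiple}, or by Bertini's
theorem. Its critical points lie on $\Lambda$. None of them is near $x=\infty$, where
$x\del_xF_k=x^d(d+O(\e)+O(1/x))$. So by lemma \ref{cluster} its critical values are $m_k$
points near $P_\rho(C)$, and $d-1$ clusters at the points $\rho^d\lambda_i$. For the
former we take the images of the paths $\gamma_p$, continued vertically from the left of
the clusters. For the $i$-th cluster we take the translate of $T_{k-1}$, continued
vertically. This is a geometric basis, labelled by $T_k$.

\begin{lemma}\label{adapted}
The last assertion of proposition \ref{affine} holds.
\end{lemma}

\proof
Move $M_k$ along $\gamma_{k+1,p}$, keeping $F_k$ fixed. The polar curves stay away from
the base locus, uniformly along the path. So for small $\e$ the critical values remain in
two groups. One stays near the points $\rho^d\lambda_i$. The other stays in
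$P_\rho(\DD_k)$ and follows the image of the motion of the critical values of $x_k$. This
includes the collision at the end, which is stable by lemma \ref{polar}\,iii). So the
contracted arc is the image of the matching path. All this persists under a small
perturbation of $F_k$.
\qed

\subsection{walls and corners}

Let $\cS$ be the space of monic polynomials. Then $\Br=\pi_1(\cS-\cD_0)$ is the braid
group of $d$ points in $\CC-C$. Take as base point $P_\rho-z_0$, with $z_0$ a little
above the critical values. Its roots are points $r_i\in\rho U_i$.

The paths from $z_0$ to the $\rho^d\lambda_i$ lift to a chain of arcs
$r_1r_2,\dots,r_{d-1}r_d$. The paths to $P_\rho(C)$ lift to arcs from $r_1$ to the $c_p$.
Together they form an embedded tree. So the meridians $\s_i$ and $\tau_p$ in the line
$P_\rho-z$ are the standard half twists and loops. By \cite[Theorem 3]{la} they generate
$\Br$, and the defining relations are the usual braid relations among the $\s_i$ and
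$$
[\tau_p,\s_i]=1\ \ (i\geq2),\qquad(\tau_p\s_1)^2=(\s_1\tau_p)^2,\qquad
[\tau_p,\s_1^{-1}\tau_q\s_1]=1\ \ (p<q).
$$

Contracting the $i$-th edge of the chain leads to $\Sigma^\circ$, at the $i$-th
\emph{wall}. Contracting a second edge of the tree leads to a node, cusp or tangency,
which we call a \emph{corner}. A braid is determined by its effect on the tree, prolonged
by a ray to infinity. Hence any two paths which carry the tree along and contract the
same edges are homotopic through such paths. So generators can be transported to walls
and corners without ambiguity.

\begin{lemma}\label{corners}
The local relations at the corners are the commutators in i), the relations ii), the
first relations in iii), and the relations iv). Relations ii) hold at their corner with
any geometric basis in place of $T_{k-1}$.
\end{lemma}

\proof
At the nodes this is lemma \ref{node}.

For the edges $i$ and $i+1$, move $\rho^d\lambda_i$ and $\rho^d\lambda_{i+1}$ together
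along the real axis, keeping the vertical paths. This lifts to a path of polynomials
whose critical points stay near $0$. It contracts the two edges, and it translates the
clusters horizontally. So lemma \ref{cusp} applies.

For the first edge and the edge to $c_p$, slide the double root along $\gamma_p$. Since
$T_{k,p}$ is adapted, it becomes a basis as in lemma \ref{tangency}. A turn of the normal
direction only conjugates it by $\s_1$, which gives another such basis. In the
coordinates of that lemma the two edges are contracted at the two ends of the segment
from $z=0$ to $z=u^2$. So the other meridian is $\tau_p$.
\qed

\subsection{gluing}

Here $\cS$ is again either of the two spaces, and $\Pi$ is a plane as in section 4.

\begin{lemma}\label{bidisc}
There is a bidisc in $\Pi$, independent of small $\e\neq0$, which carries the homotopy
type of $\Pi-\cD_\e$.
\end{lemma}

\proof
The curve is finite over the $u$-line, and it is uniformly bounded over bounded sets. It
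suffices to show that it is unramified for $|u|\geq u_0$, with $u_0$ independent of $\e$.

Let $\Pi=\{P-ux-z\}$. Near $\infty$ the branches of $\Delta$ are $x^d\beta_j(1/x)$ with
distinct $\beta_j(0)$. Put $u=\delta^{1-d}$ and $x=y/\delta$. On the $j$-th sheet
$\delta^d(P-ux+\e g)$ is a holomorphic deformation of $y^d-y$ with parameters
$(\delta,\e)$. Let $y_i\neq0$ be the critical points of $y^d-y$. We get critical values
$$
\delta^{-d}\big(\nu_i(\delta)+\e\nu_{ij}(\delta,\e)\big),
$$
where the $\nu_i(0)$ are distinct and non-zero and $\nu_{ij}(0,0)=y_i^d\beta_j(0)$. The
remaining $m_k$ critical values are $-u(c_p+o(1))$. All these values are distinct.

Let $\Pi=\{P_0+uP_1+zP_2\}$ be general in $\cP$. In homogeneous coordinates $(h:u:z)$ the
family is $hP_0+uP_1+zP_2+h\e g$. The line $h=0$ is transversal to $\cD_0$ at general
points. Apply lemma \ref{cluster} with $h\e$ in place of $\e$. In a fixed neighbourhood
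of this line the curve consists of smooth branches which meet only on $h=0$ and are
transversal to the lines $u/h=\text{const}$.
\qed

Let $\Gamma$ be a group. By a covering we mean a principal $\Gamma$-covering.

\paragraph{Definition}
Let a covering of $\cS-\cD_0$ be given. A \emph{filling} at $P\in\Sigma^\circ$ extends it
from the boundary of a small normal disc to the complement of the cluster in that disc,
with holonomy factoring through $K_{k-1}$.

\medskip
Isomorphism classes of fillings form a locally constant sheaf on $\Sigma^\circ$. This is
clear where the double root is not in $Z$. The sheaf extends across $Z$ because $K_{k-1}$
does. At a double root $\infty$ the quotient $K_{k-1}$ is defined by continuity.

\begin{lemma}\label{glue}
Suppose we are given a covering of $\cS-\cD_0$ and a continuous family of fillings on
$\Sigma^\circ$, such that the local relations hold at the corners. Then for small $\e$
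they extend to a covering of $\Pi-\cD_\e$.
\end{lemma}

\proof
Each type of singular point, with $p$ specified if it occurs, forms a connected stratum
of $\cD_0$. The validity of the local relations is locally constant along it. Every such
stratum contains a corner, except for $H_p\cap H_q$, where the relation holds already in
$\cS-\cD_0$. So the local relations hold at all singular points of $\Pi\cap\cD_0$. They
also hold at the points with a double root in $Z$, by lemma \ref{cluster} and the
definition of $K_{k-1}$.

Inside the bidisc of lemma \ref{bidisc} take small bidiscs around all these points, and
thin tubes around the rest of $\cD_0$. The fillings extend the covering over the tubes
around $\Sigma$. Over the tubes around the $H_p$ it extends uniquely. In the boundary of
a small bidisc the fundamental group of the complement of $\cD_\e$ is generated by a
fibre, and the bidisc imposes exactly the local relations. So the covering extends over
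it.
\qed

\proof[ of proposition \ref{affine}]
We perturb $P_\rho$ slightly, so that $F=F_k$ and the plane $\Pi$ through $P_\rho$ are
general. Let $\cE$ be the space of all sections which agree with $F$ on $Y^\infty$. By
lemma \ref{plane},
$$
K_k=\pi_1(\cE-\cD_Y)=\pi_1(\Pi-\cD_\e).
$$

We first check that $R_k$ holds. The map $P\mapsto P+\e g$ induces a homomorphism
$\Br\to K_k$, which gives the second relations in iii). Lemma \ref{corners} gives all the
others except $R_{k-1}$. By lemma \ref{plane}, $K_{k-1}$ is the fundamental group of the
discriminant complement for $Y_0$ in the plane of sections $h=g-ux_{k-1}-z$. By lemma
\ref{multiple} the map $h\mapsto P_\rho-\rho^d\lambda_i+\e h$ sends any given compact
part of this complement into $\cE-\cD_Y$, if $\rho$ and then $\e$ are small. It sends $t$
to $t^{(i)}$. So we have a surjection
$$
\Gamma=\langle T_k\mid R_k\rangle\longrightarrow K_k .
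$$

We construct its inverse. The local relations at the corners hold in $\Gamma$, so there
is a covering of the complement of $\cD_\e$ near each corner. Restricting it to the
complement of a neighbourhood of $\cD_0$ shows that the elements $\s_i,\tau_p\in\Gamma$
satisfy the relations of $\Br$ which belong to corners. The remaining relations of $\Br$
are in iii). This defines a covering of $\cS-\cD_0$. The elements $T_{k-1}^{(i)}$ define
a filling at the $i$-th wall.

The space $\Sigma^\circ$ consists of the configurations of $d-1$ points in $\CC-C$ with
one point marked. It is a covering of degree $d-1$ of the unmarked configuration space,
and the walls are the sheets over the base configuration. So the groupoid of paths
between walls is generated by the lifts of the standard generators:
\begin{itemize}
\item a half twist of two adjacent unmarked points;
\item a half twist of the marked point and a neighbour;
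\item a loop of an unmarked first point around $c_p$;
\item a loop of the marked first point around $c_p$.
\end{itemize}
Each of these paths can be drawn in a punctured branch of $\Sigma$ at a corner, namely a
node, a cusp, a node and a tangency respectively. The covering near that corner gives
fillings along the whole punctured branch, and they agree with the given ones at the
walls. Hence the fillings at the walls extend to a continuous family on $\Sigma^\circ$.

Lemma \ref{glue} now gives a homomorphism $K_k\to\Gamma$ which fixes every generator.
Together with lemma \ref{adapted} this completes the induction.
\qed

\section{Asymptotes}

We now let the coefficient of $x^d$ vary and vanish. Let $\cS=\cP-\{0\}$, and put
$$
\omega=\s_{d-1}\cdots\s_1\,\tau\,\s_1\cdots\s_{d-1}=\theta_k\s_1\cdots\s_{d-1}.
$$
This braid moves $r_d$ once around all other roots and all of $C$. So it commutes with
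the $\tau_p$ and with $\s_1,\dots,\s_{d-2}$. By the \emph{scalar loop} at a section $f$
we mean the loop $\alpha f$, $|\alpha|=1$, oriented counterclockwise.

\begin{lemma}\label{sphere}
We have $\pi_1(\cS-\cD_0)=\Br/\langle\langle[\omega,\s_{d-1}]\rangle\rangle$, and the
scalar loop is $\omega$. For small $\eta>0$ the loop $\alpha x^d-\ii\eta$ is $\theta_k$.
\end{lemma}

\proof
The forms without a root at $\infty$ are the multiples of monic polynomials, so they
give the group $\ZZ\times\Br$. A meridian of the removed divisor is
$(\beta x-1)Q(x)=\beta(x-1/\beta)Q(x)$, with $\beta$ on a small circle and $Q$ monic with
roots $r_1,\dots,r_{d-1}$. It is the scalar loop times $\omega^{-1}$. This proves the
first two assertions. Finally $\alpha x^d-\ii\eta=\alpha(x^d-\ii\eta/\alpha)$ represents
$\omega(\s_1\cdots\s_{d-1})^{-1}$.
\qed

\begin{prop}\label{cone}
The group $\pi_1(V-\cD)$ is presented by $T_n$ with the relations $R_n$ and v).
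\end{prop}

\proof
Let $k=n$ and let $\Gamma$ be the group so presented. For $d=2$ relation v) also implies
$[\omega,\s_1]=1$. By lemma \ref{sphere}, the covering defined by $\Br\to\Gamma$ extends
to $\cS-\cD_0$.

The fundamental group of $\Sigma^\circ$ is now generated by the loops of monic
polynomials and the scalar loop. If $d\geq3$, a simple root may pass through $\infty$
within $\Sigma^\circ$. The computation in lemma \ref{sphere} then shows that the scalar
loop is homotopic to a loop of monic polynomials. So the fillings extend to all of
$\Sigma^\circ$.

If $d=2$, consider the scalar loop $\alpha x^2$ and its normal lines $\alpha x^2-z$. The
cluster does not move, while the base point $z=\ii\eta$ traces the loop $\theta_n$. So a
filling is invariant exactly if $\theta_n$ commutes with all $t^{(1)}$, which is v).

The same computations, applied to the universal covering of $V-\cD$, show that v) holds
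in $\pi_1(V-\cD)$. By lemma \ref{binary} we get a surjection $\Gamma\to\pi_1(V-\cD)$.

By lemma \ref{binary} and Zariski's theorem on general plane sections,
$\pi_1(V-\cD)=\pi_1(\Pi-\cD_\e)$ for a general plane $\Pi\subset\cP$ and general small
$\e$. Lemma \ref{glue} gives a homomorphism from this group to $\Gamma$. Choose $\Pi$
close to a plane through the line $P_\rho-z$. Then the loops $T_n$ can be moved into
$\Pi$ along discs transversal to $\cD_0$, so the homomorphism fixes every generator.
\qed

\section{projective quotient}

The group $\pi_1(\cU_{X,d})$ is the quotient of $\pi_1(V-\cD)$ by the scalar loop. We
express this loop in the generators, by induction on $k$.

By lemma \ref{multiple} the map $h\mapsto x^d+\e h$ induces a homomorphism
$$
\iota:\ \pi_1(V-\cD_{Y_0})\longrightarrow\pi_1(V-\cD_Y).
$$
We base the source at $h_0=g-\ii R$ with $R$ large. Its image is joined to the base point
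of $T_k$ by moving $z$ vertically and increasing $\rho$ from $0$.

\begin{lemma}\label{iota}
For $t\in T_{k-1}$ we have $\iota(t)=t^{(1)}\cdots t^{(d-1)}$.
\end{lemma}

\proof
Let $b_j=g_j(0)$ be the points of $\Delta_0$, ordered by their real parts, which we may
assume distinct. We first prove the formula for their vertical basis $(t_j)$. Keep $\e$
fixed and let $\rho$ decrease to $0$. The derivative of a critical value of
$P_\rho+\e g_j$ with respect to $\e$ is the value of $g_j$ at the critical point. So the
critical values near $0$ are
$$
\rho^d\lambda_i+\e(b_j+o(1)),
$$
uniformly for small $\rho$ and $\e$. In the end those with the same $j$ gather in a small
disc around $\e b_j$. Until then the points $(i,j)$ and $(i',j')$, with $i\leq i'$, can
exchange the order of their real parts only if $i<i'$ and $j>j'$. The corresponding
generators commute, by i) and lemma \ref{corners}. So along a general path close to this
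one the vertical basis is only permuted, and the loop around the $j$-th disc is
$t_j^{(1)}\cdots t_j^{(d-1)}$.

It remains to see that the formula survives a Hurwitz move from $(s,t)$ to $(s',t')$. The
same commutation relations hold in both bases, and they give
$$
\prod_is^{(i)}\prod_it^{(i)}=\prod_i(st)^{(i)}=\prod_i(s't')^{(i)}
=\prod_is'^{(i)}\prod_it'^{(i)}.
$$
One of $s',t'$ equals one of $s,t$. So the formula holds for it, and hence for the other.
\qed

\begin{prop}\label{scalar}
The word $\zeta_k$ represents the scalar loop in $\pi_1(V-\cD_Y)$.
\end{prop}

\proof
For $k=0$ the group is free abelian on $T_0$, and the scalar loop links each hyperplane
once. Let $k\geq1$. The spaces $V-\cD_{Y_c}$ form a locally trivial family outside
finitely many $c$, which we may avoid. So the assertion for $k-1$ is transported from
$\xi_k$ to $0$.

By lemma \ref{multiple} the torus $\alpha x^d+\e\beta h_0$, $|\alpha|=|\beta|=1$, misses
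$\cD_Y$. The scalar loop is its diagonal. The $\beta$-circle is $\iota(\zeta_{k-1})$,
which lemma \ref{iota} computes.

For the $\alpha$-circle consider $\alpha x^d-\ii y+\e g$ with $\e R\leq y\leq\eta$. A
singular point would lie on a sheet of $\Lambda$ near $x=0$ and satisfy
$\ii y=\e(g_j-xg_j'/d)$. This is impossible for large $R$. So the $\alpha$-circle is
homotopic to the circle with $y=\eta$, which is $\theta_k$ by lemma \ref{sphere}.
\qed

\section{Conclusion}

\proof[ of the Main Theorem]
Proposition \ref{cone} presents $\pi_1(V-\cD)$. The homotopy sequence of the
$\CC^*$-bundle $V-\cD\to\cU_{X,d}$ adds the relation that the scalar loop is trivial. By
proposition \ref{scalar} this is vi).
\qed

\subsection{complete intersections}

Let $\hat X\subset\PP^N$ be smooth and connected of dimension $n+r$, with $n\geq1$. Fix
degrees $d_1,\dots,d_r\geq1$ and $d\geq2$. Let $\cV$ be the space of tuples
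$(s_1,\dots,s_r,f)$ of forms of these degrees which vanish transversally on $\hat X$.

A general line of tuples $s=(s_1,\dots,s_r)$ is a Lefschetz pencil on the
projectivisation of $\bigoplus\cO(d_i)$. It defines a family $X_u\subset\hat X$ with
finitely many singular members, each with one node. Let $u$ take the place of a further
function $x_{n+1}$ in the matching data. We obtain a smooth member $X$, matching data for
it, and bases $S_{n+1,p}=(a_p,b_p,\dots)$ of the free group on $S_n$.

\begin{thm}\label{ci}
The group $\pi_1(\cV)$ is presented by $T_n$ with the relations $R_n$, v), and $a_p=b_p$
for all $p$.
\end{thm}

\proof
Apply theorem \ref{zvk}\,ii) to the projection $(s,f)\mapsto s$. Its fibres are Zariski
open in a vector space, and they are non-empty over all smooth and all nodal $X_u$. The
group $G$ of the general fibre is given by proposition \ref{cone}.

Over the general line take a meridian in $\cV$ for each point where local triviality
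fails. These meridians normally generate the kernel of $\pi_1\cV^\circ\to\pi_1\cV$, and
together with $G$ they generate $\pi_1\cV^\circ$. So $\pi_1\cV$ is the quotient of $G$ by
their action.

If $X_u$ is smooth at such a point, choose a Lefschetz pencil of degree $d$ on it. This
pencil stays Lefschetz on nearby members. Its meridians generate $G$ and are fixed by the
local monodromy, so no relation arises.

If $X_u$ is nodal, transport $F_n$ along $\gamma_{n+1,p}$. We may assume that along the
path $X_u$ is transversal to $w=0$ and to $w=x_n=0$, and that $g$ is smooth on the latter
intersection. The proof of lemma \ref{adapted} applies. It shows that the monodromy is
the half twist on $(a_p,b_p)$ and fixes the other members of $T_{n+1,p}$. This imposes
exactly $a_p=b_p$.
\qed

\subsection{Remarks}

\paragraph{Example}
For $X=\PP^1$ the relations $R_1$ are Artin's, and
$\zeta_1=\s_1\cdots\s_{d-1}\s_{d-1}\cdots\s_1$. Relation v) follows from vi), and we
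recover Zariski's presentation.

\paragraph{Example}
Let $X$ be a smooth quadric of any dimension. All $m_k$ equal $2$, and there is only one
arc between two points of a disc. So we may take $S_{k,p}=S_{k-1}$, and the presentation
is completely explicit. Adding $\tau_{n,1}=\tau_{n,2}$ and omitting vi) gives the group
of pairs of equations of smooth complete intersections of type $(2,d)$ in $\PP^{n+1}$.

For a conic and $d=2$ write $T_1=(\tau_1,\tau_2,a,b)$. Then $R_1$ says that
$a,\tau_1,b,(ab)^{-1}\tau_2\,ab$ satisfy the Artin relations of type $\tilde A_3$. This
agrees with the direct description of $K_1$ as the group of configurations of four points
in $\CC^*$ with fixed product.

\subsection{duals of plane quartics}

\proof[ of proposition \ref{sharp}]
General pencils on the Fermat quartic are Lefschetz pencils. So its matching data are
shared by all nearby quartics.

For a smooth quartic, $G=\pi_1(\cU_{X,1})$ is the group of the complement of the dual
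curve, which is irreducible of degree $12$. Hence $G/G'=\ZZ/12$ acts on
$G'/G''\otimes\CC$. The characteristic polynomial of a meridian is the Alexander
polynomial of the curve, and it divides the product of the local Alexander polynomials
\cite{li}. The dual of a general quartic has only nodes and ordinary cusps. So in that
case all eigenvalues are sixth roots of unity.

The dual of the Fermat quartic is
$$
(a^4+b^4+c^4)^3=27\,(abc)^4 .
$$
The pencil spanned by the two sides has an irreducible reduced member, so its general
member is irreducible. It maps the complement of the dual curve onto an affine line, with
one fibre of multiplicity $3$ and one of multiplicity $4$. Hence $G$ surjects onto
$\ZZ/3*\ZZ/4$. The abelianised commutator subgroup of this free product is the tensor
product of the two augmentation ideals, so it contains a faithful character of $\ZZ/12$.
The same then holds for $G'/G''\otimes\CC$, and the two groups are not isomorphic.
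\qed

\end{document}
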